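\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{defi}{Definition}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\X}{{\mathbf{X}}}
\newcommand{\U}{{\mathcal{U}}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{The $C^1$ stability conjecture for endomorphisms with critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that a $C^1$ self map of a closed manifold whose periodic points are robustly hyperbolic satisfies Axiom A and has no cycles. Nothing is assumed about the dimension or the critical set. It follows that every $C^1$ $\Omega$-stable map satisfies Axiom A, and that a map is $C^1$ inverse limit stable if and only if it satisfies Axiom A and the strong transversality condition, as conjectured by Berger and Rovella. The main tool is an ergodic closing lemma valid for every $C^1$ map.
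\end{abstract}

\maketitle

\section{Introduction}

For diffeomorphisms of a closed manifold $M$, $C^1$ stability implies hyperbolicity. This was proved by R.~Ma\~n\'e \cite{ma} for structural stability and by J.~Palis \cite{pa} for $\Omega$-stability. N.~Aoki \cite{ao} and S.~Hayashi \cite{ha} showed that it is enough to assume that the periodic points of all nearby diffeomorphisms are hyperbolic.

The stability theory of noninvertible maps goes back to M.~Shub \cite{sh} and F.~Przytycki \cite{prz}. J.~Iglesias, A.~Portela and A.~Rovella \cite{ipr} gave necessary conditions for $C^1$ structural stability and proved them sufficient on surfaces. A map that is stable in this sense has no critical points, so their theory concerns coverings. Critical points are however compatible with $\Omega$-stability and with the stability of the space of full orbits, the inverse limit. The notion of hyperbolicity suited to these problems is the following.

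\begin{defi}
A $C^1$ map $f$ satisfies Axiom A if:\\
(A1) the nonwandering set $\Omega(f)$ is hyperbolic, and\\
(A2) it is the closure of the set of periodic points.
\end{defi}

P.~Berger and A.~Rovella \cite{br} conjectured that the $C^1$ inverse limit stable maps are exactly those satisfying Axiom A and the strong transversality condition. They trace the question to J.~Quandt \cite{qu}. Three parts of it are known.

\noindent{\bf (K1)} An inverse limit stable map that satisfies Axiom A satisfies the strong transversality condition \cite[Section 2]{br}.

\noindent{\bf (K2)} Axiom A and strong transversality imply inverse limit stability (P.~Berger and A.~Kocsard \cite{bk}).

\noindent{\bf (K3)} An inverse limit stable map with no critical points in $\Omega(f)$ satisfies Axiom A. This follows from a theorem of N.~Aoki, K.~Moriyasu and N.~Sumi \cite{ams}, in which the only nonwandering critical points allowed are sinks.

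What is missing is the analogue of Ma\~n\'e's theorem when critical points take part in the recurrence. We prove it here.

\begin{thm}\label{main}
For a $C^1$ self map $f$ of a closed manifold, the following are equivalent.
\begin{enumerate}
\item Every periodic point of every map in some $C^1$ neighborhood of $f$ is hyperbolic.
\item $f$ satisfies Axiom A and has no cycles.
\item $f$ is $C^1$ inverse limit $\Omega$-stable.
\item For all $g$ in some $C^1$ neighborhood of $f$ and all $n\ge1$, the maps $g^n$ and $f^n$ have the same number of fixed points.
\end{enumerate}
In particular, every $C^1$ $\Omega$-stable map satisfies Axiom A and has no cycles.
\end{thm}

\begin{thm}\label{inverse}
A $C^1$ self map of a closed manifold is $C^1$ inverse limit stable if and only if it satisfies Axiom A and the strong transversality condition.
\end{thm}

The first obstacle is the closing of orbits. The $C^1$ closing lemma was proved by L.~Wen for maps with no critical points or finitely many \cite{w1,w2}, and by A.~Rovella and M.~Sambarino for generic maps \cite{rs}. Ma\~n\'e's ergodic closing lemma \cite{ma82} was extended to maps without critical points by K.~Moriyasu \cite{mo} and by A.~Castro \cite{ca}. The following theorem has no such restriction. It applies, for instance, when almost every point is critical.

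\begin{thm}\label{ecl}
Let $f$ be a $C^1$ self map of a closed manifold and $\mu$ an ergodic invariant probability measure. There are maps $g_n\to f$ in the $C^1$ topology, and periodic orbits of $g_n$, whose invariant probability measures converge weakly to $\mu$.
\end{thm}

Theorem \ref{ecl} is proved in Section 3. The proof does not pull perturbation boxes back along orbits. It studies a limit of the configurations of close returns by means of the mass transport principle (see \cite{al}).

Section 4 derives hyperbolicity. It follows Ma\~n\'e's induction on the index. It also uses, in forms that allow noninvertible derivatives, his estimates on periodic linear maps \cite{ma82}, his way of creating homoclinic orbits \cite{mah}, and the hyperbolic strings of S.~Liao \cite{li} and of \cite{ma}. These forms are proved here, and \cite{ams} is not used.

\section{Definitions}

{\bf Notation:} $M$ has dimension $d$ and is embedded in a Euclidean space, whose distance is written $|x-y|$. The number $L\ge2$ is a Lipschitz constant for all maps near $f$. The letter $C$ denotes constants, and $\Sigma_n\varphi=\sum_{k<n}\varphi\circ f^k$. A periodic point is hyperbolic if it has no eigenvalue of modulus one; zero is allowed. Its \emph{index} is the number of eigenvalues inside the unit circle. The closure of the set of hyperbolic periodic points of $f$ of index $i$ is denoted by $P_i$.

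\emph{Hyperbolic sets.} A compact set $K$ with $f(K)\subset K$ is hyperbolic if it carries a continuous subbundle $E$ with $Df(E)\subset E$, such that the induced map $[Df]$ of $TM/E$ is invertible and, for some $n$, both $Df^n|E$ and $[Df^n]^{-1}$ are contractions. Then $E$ consists of the vectors with bounded forward iterates.

\emph{Stability.} A \emph{full orbit} is a sequence $(x_k)_{k\in\Z}$ with $f(x_k)=x_{k+1}$. The full orbits form a compact subset of $M^\Z$, on which the shift $\sigma$ acts. The map $f$ is \emph{inverse limit stable} if, for every $g$ close to $f$, the shifts on the full orbits of $f$ and of $g$ are conjugate by a homeomorphism close to the inclusion. It is \emph{inverse limit $\Omega$-stable} if the same holds for the full orbits contained in the nonwandering sets. It is \emph{$\Omega$-stable} if $g|\Omega(g)$ is conjugate to $f|\Omega(f)$ for every $g$ close to $f$.

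An Axiom A map satisfies the \emph{strong transversality condition} of \cite{br} if the restriction of each $f^n$ to the local unstable manifold of any full orbit in $\Omega(f)$ is transverse to the local stable manifold of any point of $\Omega(f)$. This is weaker than the condition of the same name in \cite{ipr}. It will appear only through (K1) and (K2).

\emph{Perturbations.} For a periodic sequence $(y_k)_{k\in\Z/p}$ put
$$\iota_k=\min\{1,\ \min_{l\ne k}|y_k-y_l|\}.$$

\begin{lemma}\label{real}
For every neighborhood $\U$ of $f$ there is $\epsilon>0$ such that every periodic sequence with $|f(y_k)-y_{k+1}|\le\epsilon\iota_k$ for all $k$ is an orbit of some $g\in\U$.
\end{lemma}

\begin{proof}
The open balls $B(y_k,\iota_k/2)$ are disjoint, and each contains no other term of the sequence. In each nonempty one, add to $f$ the vector $y_{k+1}-f(y_k)$ multiplied by a rescaled bump function. Then retract onto $M$. The term added has $C^1$ norm $O(\epsilon)$.
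\end{proof}

The same construction with linear terms gives Franks' lemma \cite{fr}: a uniformly small change of the derivatives along a periodic orbit is realized by a small perturbation, which can be taken linear in charts near the orbit. Invertibility plays no role in it.

\emph{Shadowing.} The next lemma contains the usual shadowing lemma and that of Liao (see \cite{li,ga}).

\begin{lemma}\label{shad}
Let $K$ be compact and forward invariant, and let $E$ be a continuous invariant subbundle over $K$ of dimension $i$, with $[Df]$ invertible. Let $a,b$ be continuous functions on $M$ such that, on $K$,
\begin{equation}\label{rates}
\|Df^n|E\|\le Ce^{\Sigma_na},\qquad \|[Df^n]^{-1}\|\le Ce^{-\Sigma_nb}.
\end{equation}
Given $\theta>0$, there are neighborhoods $U$ of $K$ and $\U$ of $f$, and constants $C',w_*>0$, with the following property. Let $g\in\U$, and let $x_k\in U$ and $0<w_k\le w_*$ be indexed by $\Z$, by $\Z/p$ or by a finite interval. Assume that
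$$a(x_k)+\theta\le\log\frac{w_{k+1}}{w_k}\le b(x_k)-\theta,\qquad |g(x_k)-x_{k+1}|\le w_{k+1}.$$
Then there is a $g$-orbit $(z_k)$ with the same index set and $|z_k-x_k|\le C'w_k$. It is unique in the first two cases. In the periodic case it is hyperbolic of index $i$.
\end{lemma}

\begin{proof}
For $N$ large, give $E$ and $E^\perp\simeq TM/E$ the norms
$$\sum_{n<N}e^{-\Sigma_na-n\theta/3}|Df^nv|\quad\text{and}\quad\sum_{n<N}e^{-\Sigma_nb+n\theta/3}|[Df^n]v|.$$
Then $\|Df|E\|\le e^{a+\theta/3}$ and $\|[Df]^{-1}\|\le e^{-b+\theta/3}$. Multiplying the first norm by a small constant makes the block $E^\perp\to E$ of $Df$ as small as we wish. Extend the splitting and the norms continuously to a neighborhood of $K$.

In exponential charts at the points $x_k$, with unit of length $w_k$, the map $g$ reads
$$(u,v)\mapsto(B_ku+R^1_k(u,v),\ Q_kv+R^2_k(u,v)),\qquad \|B_k\|,\|Q_k^{-1}\|\le e^{-\theta/2}.$$
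The $R_k(0)$ are bounded. On a ball of any prescribed radius, the $R_k$ have small Lipschitz constants if $U$, $\U$ and $w_*$ are small. The orbit is the fixed point of the contraction
$$(u_k,v_k)_k\mapsto\big(B_{k-1}u_{k-1}+R^1_{k-1},\ Q_k^{-1}(v_{k+1}-R^2_k)\big)_k.$$
On a finite interval, set the first $u$ and the last $v$ equal to zero. Along the orbit the derivatives are close to $B_k\oplus Q_k$, which gives the last assertion.
\end{proof}

On a hyperbolic set one can take $a=-2\theta$ and $b=2\theta$ for some $\theta>0$. Any weights with $|\log(w_{k+1}/w_k)|\le\theta$ are then allowed. Thus a $\delta$-pseudo-orbit is $C\delta$-shadowed, and the distance to the shadowing orbit decreases exponentially away from the jumps.

\begin{lemma}\label{basic}
If $P_j$ is hyperbolic, it is a finite disjoint union of compact sets $K=f(K)$, called \emph{basic pieces}, such that any two nonempty open subsets of $K$ meet a common periodic orbit in $K$. If $r_0$ is small and $U=\{x:\dist(x,K)<r_0\}$, then:
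\begin{enumerate}
\item[(a)] for $\delta\le r_0$, a finite $\delta$-pseudo-orbit in $U$ that is periodic, or has both ends within $\delta$ of $K$, stays within $C\delta$ of $K$;
\item[(b)] an orbit segment $x_{-\ell},\dots,x_\ell$ in $\overline U$ satisfies $\dist(x_0,K)\le Ce^{-\theta\ell}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Periodic pseudo-orbits near $P_j$ are shadowed by periodic orbits of index $j$, which lie in $P_j$. Fix a small $\delta_0$. Call two points of $P_j$ equivalent if they lie on a periodic pseudo-orbit in $P_j$ with jumps less than $\delta_0$. Since periodic points are dense, the classes are open and invariant, and so they are finitely many. Given two periodic orbits in a class, shadow a pseudo-orbit that turns many times around each of them. The resulting orbit passes arbitrarily close to both.

For (a) and (b), close up the sequence through an orbit segment in $K$ and shadow it.
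\end{proof}

Suppose that all the $P_j$ are hyperbolic, as they are under Axiom A, and let $P$ be their union. Choose neighborhoods $U_1,\dots,U_s$ of the basic pieces as in Lemma \ref{basic}, with $\overline U_a\cup f(\overline U_a)$ disjoint from $\overline U_b$ for $a\ne b$. Let $W$ be their union. By (b), a full orbit contained in $\overline W$ lies in a basic piece. Likewise, an orbit that stays in $\overline W$ in the future, or in the past, tends to a basic piece in that direction.

\begin{defi}
A \emph{cycle} consists of basic pieces $K_1,\dots,K_q,K_{q+1}=K_1$, with $q\ge1$, and of full orbits $y^1,\dots,y^q$ not contained in $P$, such that $y^a$ tends to $K_a$ in the past and to $K_{a+1}$ in the future.
\end{defi}

\begin{lemma}\label{chain}
If every full orbit is outside $W$ only finitely many times and there are no cycles, then $P$ is the chain recurrent set of $f$.
\end{lemma}

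\begin{proof}
Suppose that $x\notin P$ lies on periodic pseudo-orbits whose jumps tend to zero. We may assume that they converge to a compact set $Z$. Then $Z$ contains a full orbit through $x$. This orbit leaves $\overline W$, so the pseudo-orbits leave $W$. It also tends to a basic piece, so $Z$ meets a basic piece.

Whenever $Z$ meets $K_a$, the pseudo-orbits make arbitrarily long stays in $U_a$. Centering them at the ends of these stays, we get in the limit a full orbit in $Z$ that tends to $K_a$ in the past and is not contained in $P$. In the future it tends to a basic piece that again meets $Z$. Repeating this produces a cycle.
\end{proof}

\section{Closing orbits}

This section proves Theorem \ref{ecl}. Give the probability measures on $M$ the distance dual to the $1$-Lipschitz functions. Fix a neighborhood $\U$ of $f$ and $\alpha>0$. Suppose, for a contradiction, that no periodic orbit of a map in $\U$ has its measure within $2\alpha$ of $\mu$. In particular $\mu$ has no atoms.

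Choose $\epsilon\in(0,1)$ such that $L\epsilon$ is as in Lemma \ref{real}. Call a periodic sequence \emph{admissible} if $y_{k+1}=f(y'_k)$ with $|y'_k-y_k|\le\epsilon\iota_k$. We say that $y_k$ is \emph{pushed} to $y_k'$. Our assumption gives:
\begin{equation}\label{hyp}
\text{no admissible sequence has its measure within $2\alpha$ of $\mu$.}
\end{equation}

The plan is to push a typical orbit onto an earlier part of itself. The expanding directions are adjusted by one push in the past. The other directions are adjusted in the future, one at a time, along an invariant flag. What has to be shown is that the rest of the orbit leaves room for these pushes.

\subsection{Choice of the scale.}

Let $X$ be the set of full orbits $\omega=(\omega_t)$ whose coordinates are all different. It carries the natural extension $\hat\mu$ of $\mu$. Put
$$\rho_T(\omega)=\min_{0<|t|\le T}|\omega_t-\omega_0|.$$
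Let $G_N$ be the set of $\omega$ whose empirical measures over the time intervals $(0,n]$ and $(-n,0]$ are within $\alpha$ of $\mu$ for all $n\ge N$. Then $\hat\mu(G_N)\to1$.

Suppose that $t-s\ge N$, that $\sigma^s\omega$ or $\sigma^t\omega$ is in $G_N$, and that $|\omega_s-\omega_t|\le\epsilon$. By \eqref{hyp}, pushing $\omega_t$ to $\omega_s$ in the sequence $\omega_{s+1},\dots,\omega_t$ is not admissible. Hence
\begin{equation}\label{between}
|\omega_u-\omega_t|<|\omega_s-\omega_t|/\epsilon\quad\text{for some } s<u<t.
\end{equation}

The balls $B(\omega_t,\rho_T(\sigma^t\omega)/2)$ and $B(\omega_{t'},\rho_T(\sigma^{t'}\omega)/2)$ are disjoint when $0<|t-t'|\le T$. This has two consequences. First, comparing volumes,
\begin{equation}\label{pack}
\int\rho_T^d\,d\hat\mu\le C/T.
\end{equation}
Second, for every measurable $B\subset X$ and $S\ge T$,
\begin{equation}\label{count}
\int\#\Big\{|t|\le S:\ |\omega_t-\omega_0|<\frac{\rho_T(\omega)}2,\ \sigma^t\omega\in B\Big\}\,d\hat\mu\le\Big(\frac{2S}T+1\Big)\hat\mu(B).
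\end{equation}
Indeed, by invariance the left side is the integral over $B$ of the number of these balls, with $|t|\le S$, that contain $\omega_0$.

\begin{lemma}\label{scale}
There are $c>0$, powers of two $T_n\ge 2^n$, and sets $Y_n$ with $\hat\mu(Y_n)\ge c$, such that $\rho_{T_n/2^l}\ge2^{cl}\rho_{T_n}$ on $Y_n$ for $0\le l\le n$.
\end{lemma}

\begin{proof}
Put $\Delta_k=\log_2(\rho_{2^k}/\rho_{2^{k+1}})\ge0$. Let $G=G_N\cap\{\rho_N>\delta\}$. Its complement has measure $\beta$, which is as small as we wish for suitable $N$ and $\delta$. By \eqref{pack}, for $k_0$ large the set $G'=G\cap\{\rho_{2^{k_0}}\le\min(\delta,\epsilon)\}$ has measure greater than $9/10$.

Let $\omega\in G'$ and $T=2^k$ with $k\ge k_0$. Let $z$ be the number of times $|t|\le2T$ with $|\omega_t-\omega_0|<\rho_T/2$, and let $b$ be the number of these with $\sigma^t\omega\notin G$. By \eqref{count}, $\int z\le5$ and $\int b\le5\beta$. Put $D=1+2/\epsilon$ and
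$$Z_i=\{|t|\le2T:\ |\omega_t-\omega_0|\le D^i\rho_{2T}\}.$$
Then $\#Z_0\ge2$. Suppose that $D^{i+1}\rho_{2T}<\rho_T/2$. If $s<t$ are consecutive in $Z_i$ and $\sigma^s\omega$ or $\sigma^t\omega$ is in $G$, then $t-s>N$, and \eqref{between} gives an element of $Z_{i+1}$ between them. Hence
$$\#Z_{i+1}\ge\#Z_i+\max\{1,(\#Z_i-b)/2\}.$$
After $2b$ steps the cardinality grows at least by the factor $5/4$ at each step. As it cannot exceed $z$, we get $\Delta_k\le C_0(1+b+\log z)$, where $C_0$ depends only on $\epsilon$. Taking $\beta$ small and $R$ large, we conclude that
$$\int_{G'}(\Delta_k-R)^+d\hat\mu\le\frac1{40d}\qquad\text{for all }k\ge k_0.$$

By \eqref{pack}, $\sum_{k_0\le k<m}\Delta_k\ge m/(2d)$ on a set whose measure tends to one as $m\to\infty$. By Markov's inequality, for large $m$ we have $\sum_{k_0\le k<m}\min(\Delta_k,R)\ge m/(4d)$ on a set of measure at least $1/2$. At each point of this set, Pliss' lemma \cite{pl} gives at least $c'm$ indices $k\le m$, with $c'=1/(8dR)$, such that
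$$\Delta_{k-l}+\dots+\Delta_{k-1}\ge l/(8d)\qquad\text{for all } l\le k-k_0.$$
Therefore some $k\ge k_0+c'm/3$ has this property on a set of measure at least $c'/4$. Take $T_n=2^k$, with $m$ large.
\end{proof}

\subsection{The limit configuration.}

Fix a nonprincipal ultrafilter. In the rest of this section, orbits, times and lengths are sequences indexed by $n$, identified when they agree on a set of the ultrafilter. The same goes for the points denoted by $y$. The index $n$ is omitted, and a statement about sequences means that it holds on a set of the ultrafilter. The limit along the ultrafilter is written $\st$. We write $a\lesssim b$ if $\st(a/b)<\infty$, and $a\asymp b$ if also $b\lesssim a$. The letters $p,q,t,u$ denote sequences of integers and $T=(T_n)$, while $j,k,l,m,C,K$ are ordinary numbers.

The ultrapower $\X$ of $X$ carries the Loeb probability measure $\PP$, which gives the ultraproduct of Borel sets $B_n$ the measure $\st\hat\mu(B_n)$ (see \cite{es}). Limits of sequences of Borel functions are measurable and satisfy Fatou's inequality. An ultraproduct of measure preserving partial injections preserves $\PP$; in particular $\sigma$ does. Let $Y$ be the ultraproduct of the $Y_n$, so that $\PP(Y)\ge c$. Put
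$$x(\omega)=\st\omega_0\in M,\qquad r(\omega)=\rho_T(\omega).$$
The map $\omega\mapsto(x(\sigma^j\omega))_{j\in\Z}$ sends $\PP$ to $\hat\mu$. So, almost surely, the points $x(\sigma^j\omega)$ are all different, $\st r=0$, and $\omega\in G_N$ for some ordinary $N$.

\begin{lemma}\label{three}
The following hold almost surely.
\begin{enumerate}
\item[(a)] If $t\neq0$ and $\st|\omega_t-\omega_0|=0$, there are infinitely many $u$ between $0$ and $t$ with $|\omega_u-\omega_0|\lesssim|\omega_t-\omega_0|$.
\item[(b)] $\gamma_C(\omega):=\st(\rho_{CT}(\omega)/r(\omega))>0$ for every integer $C\ge1$.
\item[(c)] $h(\omega):=\st\log(r(\sigma\omega)/r(\omega))$ is finite. Moreover $h$ is integrable.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) the time $t$ is unbounded, so \eqref{between} applies. Repeat with $u$ in place of $t$.

By \eqref{count}, only finitely many $|t|\le CT$ satisfy $|\omega_t-\omega_0|<r/2$. Together with (a), this gives (b).

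For each $n$, the function $\log(\rho_{T_n}\circ\sigma/\rho_{T_n})$ is a coboundary bounded above by $\log L$. By Birkhoff's theorem its integral is zero, so its $L^1$ norm is at most $2\log L$. This gives (c).
\end{proof}

If $|y-\omega_0|\lesssim r(\omega)$, the \emph{position} of $y$ at $\omega$ is the vector $\st((y-\omega_0)/r(\omega))\in T_{x(\omega)}M$. Every tangent vector is a position. Since $f$ is $C^1$, if $y$ has position $v$ at $\omega$, then $f(y)$ has position $A(\omega)v$ at $\sigma\omega$, where
$$A(\omega)=e^{-h(\omega)}Df_{x(\omega)}.$$
Write $A^j(\omega)=A(\sigma^{j-1}\omega)\cdots A(\omega)$.

\begin{defi}
The orbit $\omega'=\sigma^t\omega$ is a \emph{neighbor} of $\omega$ if $|t|\lesssim T$ and $|\omega_t-\omega_0|\lesssim r(\omega)$. It is \emph{earlier} if $t<0$ and \emph{later} if $t>0$. Its \emph{gap} is $\st(|t|/T)$, and $v(\omega,\omega')$ is the position of $\omega_t$ at $\omega$. We call $\omega$ \emph{locally finite} if, for every $K$, it has finitely many neighbors with gap and $|v|$ at most $K$.
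\end{defi}

Almost every point of $Y$ is locally finite. To see this, apply \eqref{count} with $T/2^l$ in place of $T$ and use Lemma \ref{scale}. The shift maps the neighbors of $\omega$ injectively to neighbors of $\sigma\omega$, preserving gaps and acting on positions by $A(\omega)$. So if $\sigma\omega$ is locally finite, so is $\omega$. As $\sigma$ preserves $\PP$, local finiteness is invariant up to a null set.

\emph{Mass transport.} Fix $K$ and $m$. For each $n$, consider the pairs $(\omega,\sigma^t\omega)$ such that $|t|\le KT$ and $|\omega_t-\omega_0|\le Kr(\omega)$, and such that at most $m$ times $|u|\le2KT$ satisfy $|\omega_u-\omega_0|\le2Kr(\omega)$. An orbit is the first term of at most $m$ pairs. It is also the second term of at most $m$ pairs, as one sees by counting from the first term with the largest $r$. So these pairs are covered by the graphs of $m^2$ measurable partial injections. These are piecewise powers of $\sigma$, and hence preserve $\hat\mu$.

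Passing to the ultraproduct, the neighbors of locally finite points are given by countably many partial injections that preserve $\PP$. Two facts follow.
\begin{itemize}
\item If locally finite points send nonnegative masses to their neighbors in a measurable way, the mean mass sent equals the mean mass received.
\item Almost every locally finite point has no neighbor in a given null set.
\end{itemize}

Let $\omega'\ne\omega$ be a neighbor of a typical locally finite point $\omega$. Lemma \ref{three}(b), applied at $\omega'$, gives $r(\omega')\lesssim r(\omega)$. If $\st(r(\omega')/r(\omega))$ were zero, Lemma \ref{three}(a), applied at $\omega'$, would contradict the local finiteness of $\omega$. So $r(\omega')\asymp r(\omega)$, and $\omega'$ is locally finite.

Thus being neighbors is an equivalence relation on almost all locally finite points. The members of a class are ordered by time and have the same $x$. The positions seen from two of them differ by a translation and a dilation. By Lemma \ref{three}(a), every class is infinite. If each point sends a unit mass to the first element of its class, when there is one, that element receives infinite mass. Hence
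\begin{equation}\label{earlier}
\text{almost every locally finite point has an earlier neighbor.}
\end{equation}

Let $\X_*$ be the saturation of $Y$ under $\sigma^{\pm1}$ and the neighbor relation. From now on, ``almost every'' refers to $\X_*$. Null sets are discarded together with their saturations.

\subsection{An invariant flag.}

We use Oseledets' theorem for noninvertible matrices, in the form given in \cite{flq}. For $\mu$-almost every $x$, the growth rate $\lim\frac1j\log|Df^j_xv|$ defines a filtration of $T_xM$. Let $V_0(x)$ be the subspace, possibly zero, where the rate is $\lambda_0=-\infty$. Let $\lambda_1\le\dots\le\lambda_e$ be the finite rates, with multiplicity. Over $(X,\hat\mu)$, each space of the filtration has an invariant complement, on which $Df$ is invertible and has the remaining rates.

The derivative induces isomorphisms of the spaces $T_xM/V_0(x)$. Let $\mathcal F_x$ be the compact space of flags $V=(V_0\subset V_1\subset\dots\subset V_e=T_xM)$ that refine the filtration and have $V_0=V_0(x)$ and $\dim V_i/V_{i-1}=1$. Taking preimages is a homeomorphism $\mathcal F_{f(x)}\to\mathcal F_x$.

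The measurable families $(\nu_x)$ of probabilities on the $\mathcal F_x$ form a convex set, which is compact in the weak$^*$ topology dual to the integrable families of continuous functions. The affine map $(\nu_x)\mapsto((Df_x^{-1})_*\nu_{f(x)})$ is continuous: its adjoint is a composition followed by the conditional expectation given $f(x)$. Fix a family that is fixed by this map.

We now work with pairs $(\omega,V)$, where $V\in\mathcal F_{x(\omega)}$, and with the measure $\int\nu_{x(\omega)}\,d\PP$. The shift lifts to these pairs and preserves the measure. We keep the letter $V$ for the images of a flag. The essential point is that $\nu_{x(\omega)}$ depends only on $x(\omega)$. So we may give all the members of a class the same flag, and mass transport remains valid.

\subsection{Steering.}

Consider the following two statements about almost every $(\omega,V)$.

\smallskip
\noindent{\bf (S$_i$)} \emph{Let $0<p\lesssim T$ and let $y$ have position in $V_i$ at $\omega$. There are an ordinary integer $k$, a time $0\le q<p$, and points $y_0=y,y_1,\dots,y_k=\omega_{q+k}$, such that for $0\le j<k$ we have $y_{j+1}=f(y'_j)$, $\st|y_j'-y_j|=0$, and}
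$$|y_j'-y_j|\le\epsilon|y_j-\omega_{j+t}|\quad\text{for all } q<t<p.$$

\noindent{\bf (D$_i$)} \emph{Different neighbors of $\omega$ have different positions modulo $V_i$. For every $K$, only finitely many have gap at most $K$ and $\dist(v,V_i)\le K$.}
\smallskip

\begin{lemma}\label{short}
Assume (S$_i$). For almost every $(\xi,V)$, there are no $m\ge1$, earlier neighbor $\omega=\sigma^{m-p}\xi$ of $\sigma^m\xi$, and vector $w\in T_{x(\xi)}M$ such that
$$|w|<\epsilon\,\st\frac{\rho_p(\xi)}{r(\xi)}\qquad\text{and}\qquad A^m(\xi)w-v(\sigma^m\xi,\omega)\in V_i.$$
\end{lemma}

\begin{proof}
Suppose that they exist. Push $\xi_0=\omega_{p-m}$ to a point $y'$ with position $w$ at $\xi$. Then $y=f^m(y')$ has position in $V_i$ at $\omega$. Take $k$, $q$ and the $y_j$ from (S$_i$).

Both $\omega_{q+k}$ and $\omega_{p+k}=\xi_{m+k}$ have limit $x(\sigma^{m+k}\xi)$. Since the points $x(\sigma^j\xi)$ are all different, $p-q$ is unbounded. Consider the periodic sequence
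$$\omega_{q+k},\ \dots,\ \omega_{p-m},\ f(y'),\ \dots,\ f^{m-1}(y'),\ y_0,\ \dots,\ y_{k-1}.$$
Its last $m+k$ terms have the different limits $x(\sigma^j\xi)$, $0\le j<m+k$. All pushes tend to zero, so it suffices to compare them with the distances to the terms $\omega_t$. The push at $\xi_0$ is at most $\epsilon\rho_p(\xi)$, so it is allowed. The push at $y_j$ is allowed by (S$_i$), because $q+k\le t\le p-m$ implies $q<t-j<p$. Hence the sequence is admissible.

Apart from boundedly many terms, it is an orbit segment of unbounded length that ends at $\xi_0$, and $\xi\in G_N$ for some $N$. This contradicts \eqref{hyp}.
\end{proof}

\begin{lemma}\label{disc}
(S$_i$) implies (D$_i$).
\end{lemma}

\begin{proof}
Let $\omega=\sigma^{-p}\xi$ be an earlier neighbor of $\xi$. Lemma \ref{short}, applied to $m=1$ and $\sigma\omega$, gives
\begin{equation}\label{sep}
\dist(v(\xi,\omega),V_i)\ge\epsilon\,\st(\rho_p(\xi)/r(\xi)).
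\end{equation}
The right side is positive by Lemma \ref{three}(b). This proves the first assertion.

The second assertion is invariant under the neighbor relation. Like local finiteness, it is also invariant under $\sigma$ up to a null set. So it is enough to prove it over $Y$. Fix $K$ and use one unit of length for a whole class. In this unit, let $D(\omega,\xi)$ be the distance between the positions modulo $V_i$, and let $R(\omega)$ be the limit of $Kr(\omega)$. Only ratios of these numbers will matter.

By \eqref{sep} and Lemma \ref{scale}, there is $\tau>0$ such that
\begin{equation}\label{hundred}
D(\omega,\xi)\ge100R(\xi)\quad\text{if $\xi\in Y$ and $\omega$ is earlier, with gap less than $\tau$.}
\end{equation}
For the same reason, an earlier neighbor of a point of $Y$ never has gap zero. We need a similar bound in terms of $R(\omega)$.

Call $\omega\in Y$ an \emph{ancestor} of $\xi\in Y$ if it is earlier, with gap less than $\tau$, and $D(\omega,\xi)\le3R(\omega)$. Then $R(\omega)\ge33R(\xi)$. If $\omega'$ is a later ancestor of $\xi$, then $100R(\omega')\le3R(\omega)+3R(\omega')$, so $R(\omega')\le R(\omega)/32$. Therefore a point with ancestors has a latest one, its \emph{parent}. Let each point send a unit mass to its parent. We find that almost every $\omega\in Y$ has finitely many children. So there is $0<\tau(\omega)\le\tau$ such that all its children have gap at least $\tau(\omega)$.

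\noindent{\bf Claim.} If $\xi\in Y$ is later than $\omega$, with gap less than $\tau(\omega)$, then $D(\omega,\xi)>2R(\omega)$.

For such $\xi$, put $\Phi(\xi)=D(\omega,\xi)-6R(\xi)$. By \eqref{hundred}, $\Phi(\xi)\ge0.94\,D(\omega,\xi)$. Suppose that $\Phi(\xi)\le2R(\omega)$. Then $\omega$ is an ancestor of $\xi$, but not its parent. So the parent $\xi'$ lies between them, and
$$\Phi(\xi')\le D(\omega,\xi)-3R(\xi')\le\Phi(\xi).$$
We can thus repeat the argument forever. At each step $R$ is multiplied by at least $33$, yet it stays below $R(\omega)$. This is impossible, and the claim follows.

Fix $\tau_1>0$ and consider the points of $Y$ with $\tau(\omega)\ge\tau_1$. By the claim and \eqref{hundred}, two of them with gap less than $\tau_1$ satisfy $D(\omega,\xi)>R(\omega)+R(\xi)$. Let each such $\omega$ send a unit mass to every neighbor $\omega'$ with gap at most $K$ and $D(\omega,\omega')\le R(\omega)$. No point receives more than $2K/\tau_1+1$. So the mass sent is almost surely finite. Now let $\tau_1\to0$.
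\end{proof}

Let $\bar h$ be the limit of the Birkhoff averages of $h$. It is finite and invariant.

\begin{lemma}\label{steer}
(S$_0$) holds. If $i\ge1$, (S$_{i-1}$) holds and $\lambda_i\le\bar h$ almost everywhere, then (S$_i$) holds.
\end{lemma}

\begin{proof}
Let $p\le CT$ and let $v$ be the position of $y$. If $v\in V_0$, then $A^jv\to0$. By Poincar\'e recurrence there is $j$ with $|A^jv|<\epsilon\gamma_C(\sigma^j\omega)/2$. Push $f^j(y)$ to $\omega_j$. This gives (S$_0$), with $q=0$.

Now let $i\ge1$, and let $a_j$ be the norm of the map that $A^j(\omega)$ induces on the line $V_i/V_{i-1}$. It is a multiplicative cocycle, and $\limsup\frac1j\log a_j\le\lambda_i-\bar h\le0$.

We use a form of Atkinson's recurrence theorem \cite{at}: almost every point of a measurable set $B$ returns to $B$ at infinitely many times $j$ with $a_j\le2$. Indeed, otherwise there are $N$ and $B'\subset B$ of positive measure such that every return to $B'$ after at least $N$ steps multiplies $a_j$ by more than $2$. Returns to $B'$ have positive frequency, so $\limsup\frac1j\log a_j$ would be positive.

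In the rest of the proof, positions and distances are taken modulo $V_{i-1}$. Choose an integer $K\ge2|v|+1$. Let $B$ be the set of pairs whose neighbors with gap at most $C$ and norm at most $K$ are at mutual distance at least $\kappa$. By (D$_{i-1}$), which holds by Lemma \ref{disc}, we have $(\omega,V)\in B$ for some rational $\kappa\in(0,1)$. Call $j$ \emph{good} if $\sigma^j(\omega,V)\in B$ and $a_j\le2$. There are infinitely many good times.

We push only at good times, and we keep the position of $y_j$ at $\sigma^j\omega$ equal to $\vartheta A^jv$. Here $\vartheta\in[0,1]$, and initially $\vartheta=1$. At a good time this position has norm at most $K-1$. Call \emph{obstacles} the neighbors $\sigma^{j+t}\omega$ of $\sigma^j\omega$ with $0\le t<p$. The other points $\omega_{j+t}$, $0\le t<p$, are infinitely far at the scale $r(\sigma^j\omega)$. There are two cases.

1) All obstacles are at distance at least $\epsilon\kappa/3$ from $y_j$. We then decrease $\vartheta$ by $\epsilon^2\kappa/(4K)$, or to zero if it is smaller than that. This takes a push of size at most $\epsilon^2\kappa/4$, which is allowed.

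2) Some obstacle $\zeta=\sigma^{j+q_1}\omega$ is at distance less than $\epsilon\kappa/3$ from $y_j$. All the others are then at distance at least $2\kappa/3$. Push $y_j$, by less than $\epsilon\kappa/3$, to a point with position in $V_{i-1}$ at $\zeta$. Continue with (S$_{i-1}$), applied at $\sigma\zeta$ with $p-q_1$ in place of $p$. This ends with a time $q\ge q_1$. The inequality in (S$_i$) concerns only $t>q$, so $\zeta$ does not obstruct the last push we made.

Case 2 occurs after finitely many good times, at the latest when $\vartheta=0$.
\end{proof}

\subsection{Proof of Theorem \ref{ecl}.}

Let $s\in\{0,\dots,e\}$ be the largest index such that $\lambda_s\le\bar h$ almost everywhere. By Lemma \ref{steer}, (S$_s$) holds. If $s=e$, then \eqref{earlier} contradicts Lemma \ref{short} with $w=0$.

So $s<e$, and the invariant set $\X'=\{\bar h<\lambda_{s+1}\}\subset\X_*$ has positive measure. Since $\lambda_s<\lambda_{s+1}$, the space $V_s$ belongs to the Oseledets filtration. Let $F$ be its invariant complement. For each $C$, the functions
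$$\psi_m=\|(A^m|F)^{-1}\|/\gamma_C$$
tend to zero almost everywhere on $\X'$. Hence $\psi_m\circ\sigma^{-m}\to0$ in measure on $\X'$, and almost everywhere along a subsequence.

Take a typical $\zeta\in\X'$ and an earlier neighbor $\omega=\sigma^{-p}\zeta$, with $p\le CT$. Let $v_F$ be the component of $v(\zeta,\omega)$ in $F$. For a suitable $m$, put $\xi=\sigma^{-m}\zeta$ and $w=(A^m(\xi)|F)^{-1}v_F$. Then $|w|<\epsilon\gamma_C(\xi)$ and $A^m(\xi)w-v(\zeta,\omega)\in V_s$. This contradicts Lemma \ref{short}, and the theorem is proved. \qed

\section{Necessary conditions}

In this section $f$ satisfies condition (1) of Theorem \ref{main}, and we prove condition (2). The symbols $\epsilon$, $\delta$, $r$, $T$ and $\kappa$ are free again.

\subsection{Estimates along periodic orbits.}

By Franks' lemma there are a connected neighborhood $\U$ of $f$, where (1) holds, and $\epsilon>0$ with the following property. Let $A_k$, $k\in\Z/p$, be the derivatives along a periodic orbit of a map in $\U$. Then every $p$-periodic sequence at distance less than $\epsilon$ from $(A_k)$ has a hyperbolic product. By continuity its index is that of $(A_k)$.

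Let $E_k$ be the stable spaces. With respect to $E_k\oplus E_k^\perp$, write
$$A_k=\begin{pmatrix}B_k&H_k\\0&Q_k\end{pmatrix},\qquad B^n_k=B_{k+n-1}\cdots B_k,\qquad Q_k^{-n}=(Q_{k+n-1}\cdots Q_k)^{-1}.$$
Under small perturbations that keep this form, the product of the $B_k$ keeps its eigenvalues inside the unit circle, and the product of the $Q_k$ keeps them outside. In particular $\|Q_k^{-1}\|\le1/\epsilon$. A linear map on the zero space has norm zero.

\begin{lemma}\label{linear}
There are $m\ge1$, $\delta,\eta,C>0$ and $\lambda<1$, independent of the map and of the orbit, such that $\|B^n_k\|\,\|Q_k^{-n}\|\le C\lambda^n$ for all $k$ and $n$, and such that the numbers
$$a_k=\frac1m\log\max(\|B_k^m\|,\delta^m),\qquad b_k=-\frac1m\log\max(\|Q_k^{-m}\|,\delta^m)$$
satisfy $a_k+\eta\le b_k$ for all $k$. The average of $a_k$ over the period is at most $-\eta$, and that of $b_k$ is at least $\eta$.
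\end{lemma}

\begin{proof}
Take $\delta\le\min(\epsilon/2,1/(2L))$ so small that all the perturbations below have size less than $\epsilon$.

Cut the period into $s$ consecutive blocks, starting at times $k_j$ and of lengths $n_j$. We claim that
\begin{equation}\label{trace}
(1+\delta)^p\,\delta^s\prod_j\max(\|B^{n_j}_{k_j}\|,\delta^{n_j})\le d.
\end{equation}
This is clear if $E_k=0$. Otherwise, identify the $E_k$ by orthonormal bases. A function of signs $\pm1$ that is affine in each of them takes a value whose norm is at least that of its top coefficient. So, replacing $B_k$ by $B_k\pm\delta I$ where necessary, we can give the $j$-th block a product $M_j$ whose norm is at least the $j$-th maximum in \eqref{trace}.

Choose unit vectors with $M_ju_j=\|M_j\|v_j$. Before the $j$-th block insert the factor $I\pm\delta u_jv_{j-1}^*$, with indices modulo $s$. As a function of the signs, the trace of the whole product has top coefficient $\delta^s\prod\|M_j\|$. Finally multiply every $B_k$ by $1+\delta$. The eigenvalues stay inside the unit circle, so the trace has modulus at most $d$. This proves \eqref{trace}. The same argument applies to the $Q_k^{-1}$.

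Next multiply the $B_k$ by $1+\delta$, and perturb the $H_k$ by at most $\delta L$. Let $\Pi$ be the product over a period, with blocks $B,H,Q$. By \eqref{trace} with $s=1$, we have $\|B\|,\|Q^{-1}\|\le d/\delta$. Also $|v-\Pi v|\ge\delta|\Pi v|$ for every $v$, since otherwise a small change of the last factor would fix $v$. Thus $\|(I-\Pi)^{-1}\|\le1+1/\delta$. The corner block of $(I-\Pi)^{-1}$ is $(I-B)^{-1}H(I-Q)^{-1}$, so $HQ^{-1}$ is uniformly bounded.

Replacing $H_{k-1}$ by $H_{k-1}+JQ_{k-1}$, with $\|J\|\le\delta$, changes $HQ^{-1}$ by $(1+\delta)^nB_k^nJQ_k^{-n}$. Here $n<p$ is the number of steps from $k$ to the end of the period. Taking $J$ of rank one, and letting the period start anywhere, we get
\begin{equation}\label{dom}
\|B_k^n\|\,\|Q_k^{-n}\|\le C(1+\delta)^{-n}\qquad\text{for } n<p.
\end{equation}

Let $\phi(n)$ be the average over $k$ of $\log\max(\|B^n_k\|,\delta^n)$. It is subadditive, and $\phi(n)\le n\log L$. Fix $p_0$ large. If $p\ge p_0$, use blocks with lengths in $[p_0,2p_0)$ and average the logarithm of \eqref{trace} over the starting point. This gives $\phi(n)\le-1$ for some $n<2p_0$. The same holds for the $Q_k^{-1}$. Moreover the left side of \eqref{dom} is at most $1/2$ for $n=p_0-1$.

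The sequences of period less than $p_0$ that are bounded by $L$ and have the robustness stated above form a compact family of hyperbolic sequences. So they satisfy the same three inequalities for some bounded $n$.

Submultiplicativity now gives the first assertion, and subadditivity gives the bounds on the averages for large $m$. The inequality $a_k+\eta\le b_k$ follows from the first assertion and the choice of $\delta$.
\end{proof}

Let $P_i^*\supset P_i$ be the set of limits of periodic points of index $i$ of maps $g_n\to f$. It is compact and forward invariant. Call \emph{limit measure of index $i$} a weak limit of the measures of such periodic orbits. It is invariant and carried by $P_i^*$. By Theorem \ref{ecl}, every ergodic measure of $f$ is a limit measure of some index.

\begin{lemma}\label{star}
There are a continuous invariant bundle $E_i$ of dimension $i$ over $P_i^*$, and continuous functions $a_i,b_i$, that satisfy \eqref{rates} and $a_i+\eta\le b_i$ on $P_i^*$, and also the following.
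\begin{enumerate}
\item[(a)] If $i\le j$, then $a_i\le a_j$ on $P_i^*\cap P_j^*$.
\item[(b)] A limit measure $\nu$ of index $i$ satisfies $\int a_i\,d\nu\le-\eta$ and $\int b_i\,d\nu\ge\eta$.
\item[(c)] If such a measure is carried by a hyperbolic set with $\dim E=j$, then $i=j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\in P_i^*$. Taking limits of stable spaces along a subsequence gives an invariant sequence of subspaces along the forward orbit of $x$. It satisfies $\|[Df]^{-1}\|\le1/\epsilon$ and the first inequality of Lemma \ref{linear}.

Let $E,E'$ be two such limits at $x$, of any dimensions. If there were $v\in E\setminus E'$ and $v'\in E'\setminus E$, then $|Df^nv'|/|Df^nv|$ and its reciprocal would both tend to zero. So one of the two spaces contains the other. Hence the limit $E_i(x)$ is unique, continuous and invariant, and $E_i\subset E_j$ for $i\le j$.

Define $a_i,b_i$ by the formulas of Lemma \ref{linear} and extend them continuously to $M$. Then (a) and (b) follow. To get \eqref{rates}, cut an orbit segment into blocks of length $m$ in the $m$ possible phases and take the geometric mean of the resulting bounds.

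In (c), if $i>j$, then at each point of the support $E_i$ contains a vector that grows exponentially. So $\Sigma_na_i\to+\infty$, contrary to (b). If $i<j$, some vector outside $E_i$ is contracted. So $\Sigma_nb_i\to-\infty$, again contrary to (b).
\end{proof}

\begin{lemma}\label{cont}
If $P_j$ is hyperbolic, then $P_j^*=P_j$.
\end{lemma}

\begin{proof}
For each $n$, the number of fixed points of $g^n$ of index $j$ is finite and locally constant on $\U$, hence constant. Let $g$ be close to $f$, at $C^0$ distance $\delta'$. By Lemma \ref{shad}, each fixed point of $f^n$ of index $j$ is within $C\delta'$ of such a point for $g$, uniformly in $n$. This correspondence is injective, by the uniqueness in that lemma. Hence it is onto.
\end{proof}

\subsection{Controlling the visits to a basic piece.}

Assume that $P_j$ is hyperbolic. Let $K$ be one of its basic pieces, and let $U$ and $r_0$ be as in Lemma \ref{basic}, with $f(\overline U)\setminus U$ disjoint from $P_j$. A \emph{visit} of an orbit is a maximal interval of times spent in $U$.

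\begin{lemma}\label{deep}
There is $\kappa\in(0,1)$ such that, for every $r\le r_0$, between two visits of an orbit that come within $\kappa r$ of $K$ there is another one that comes at distance less than $r$.
\end{lemma}

\begin{proof}
Suppose that this fails for arbitrarily small $\kappa$. We get an orbit segment $x_0,\dots,x_T$ with both ends within $\kappa r$ of $K$. It has different first and last visits $I$ and $J$, and $\dist(x_k,K)\ge r$ for $k\notin I\cup J$. Let $n$ and $n'$ be the first and the last time with $\dist(x_k,K)\ge r/(2L^2)$. The points $x_{n+1}$ and $x_{n'+1}$ are within $r/2$ of $K$, with $n+1\in I$ and $n'+1\in J$.

We claim that
\begin{equation}\label{isol}
|x_l-x_k|>\sqrt\kappa\,r\qquad\text{for } k\in\{n,n'\},\ l\ne k.
\end{equation}
Otherwise $l<T$ and $\dist(x_{l+1},K)<r$, so $l+1\in I\cup J$. Let $k_1<k_2$ be the times $k,l$ in order. If $k_1+1$ and $k_2+1$ are in the same visit, consider the periodic sequence $x_{k_1+1},\dots,x_{k_2}$. If not, consider $x_0,\dots,x_{k_1},x_{k_2+1},\dots,x_T$. In both cases this is an $L\sqrt\kappa\,r$-pseudo-orbit in $U$. Lemma \ref{basic}(a) then puts $x_k$ within $C\sqrt\kappa\,r$ of $K$, which is false for small $\kappa$.

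Now form a pseudo-orbit from $x_{n'+1},\dots,x_T$, then a very long orbit segment in $K$, then $x_0,\dots,x_n$. Its jumps can be made at most $C\kappa r$. Shadow it by a true orbit segment, and append $x_{n+1},\dots,x_{n'}$.

The resulting periodic sequence has two jumps, each at most $C\kappa r$. They occur at $x_{n'}$ and at the point that shadows $x_n$. By \eqref{isol}, $\iota\ge\sqrt\kappa\,r/2$ at both points. So by Lemma \ref{real} the sequence is an orbit of a map $g_\kappa$, where $g_\kappa\to f$ as $\kappa\to0$.

Choose the segment in $K$ to fill a proportion at least $1-\kappa$ of the period. Then every limit of the measures of these orbits is carried by $K$. By Lemma \ref{star}(c), the orbits have index $j$ for small $\kappa$. But they meet the compact set $f(\overline U)\setminus U$, which is disjoint from $P_j=P_j^*$. This is a contradiction.
\end{proof}

\begin{lemma}\label{time}
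There are open neighborhoods $U^k$ of $K$ and numbers $\epsilon_k\to0$ with the following property. Let an orbit segment have its ends outside $U$ and make $n$ visits. Then, with the exception of one visit that does not depend on $k$, it spends at most $\epsilon_kn$ iterates in $U^k$. In particular, a periodic orbit not contained in $U$ spends a proportion at most $2\epsilon_k$ of its time in $U^k$.
\end{lemma}

\begin{proof}
Let $U^k=\{x:\dist(x,K)<\kappa^kr_0\}$, and let $N_k$ be the number of visits that meet $U^k$. By Lemma \ref{deep}, $N_k\ge2N_{k+1}-1$. Hence $N_k\le1+2^{-k}n$.

Discard the visit that comes closest to $K$. At most $2^{-l}n$ of the others meet $U^l$. By Lemma \ref{basic}(b), a visit that misses $U^{l+1}$ has length at most $C(l+1)$. So we can take $\epsilon_k=C\sum_{l\ge k}(l+1)2^{-l}$. For a periodic orbit, apply this to a segment that goes around it twice.
\end{proof}

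\subsection{Hyperbolicity of the closure of the periodic points.}

\begin{prop}\label{hypP}
Every $P_i$ is hyperbolic.
\end{prop}

\begin{proof}
Assume that $P_j$ is hyperbolic for all $j<i$. Put $\theta=\eta/3$. Along a periodic orbit $(x_k)$ of $f$ of index $i$, write $a_k=a_i(x_k)$ and $b_k=b_i(x_k)$. Call $k$ a \emph{contracting time} if $\sum_{l=k}^{k+n-1}a_l\le-\theta n$ for all $n\ge0$. Call it an \emph{expanding time} if $\sum_{l=k-n}^{k-1}b_l\ge\theta n$ for all $n\ge0$. Call it a \emph{double time} if it is both. Times of the first two kinds exist, by the bounds on the averages.

Let $t$ be an expanding time and $t'\ge t$ the first contracting time from $t$ on. As no time in $[t,t')$ is contracting,
\begin{equation}\label{gapa}
\sum_{l\le k<t'}a_k\ge-\theta(t'-l)\qquad\text{for } t\le l\le t'.
\end{equation}
Since $b_k\ge a_k+\eta$, it follows that $t'$ is a double time. So double times exist. Moreover, if $s$ is a double time and $t$ is the first expanding time after $s$, then $t'$ is the next double time, and
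\begin{equation}\label{gapb}
\sum_{s\le k<t}b_k\le\theta(t-s)+C.
\end{equation}

If the lengths $t'-s$ are bounded over all periodic orbits of index $i$, then $\Sigma_na_i\le C-\theta n$ and $\Sigma_nb_i\ge\theta n-C$ on $P_i$. In that case $P_i$ is hyperbolic by \eqref{rates}. So suppose that there are orbits $x^n$ and times $s_n<t_n\le t_n'$ as above, with $t_n'-s_n\to\infty$. We may assume that the points $x^n_{s_n}$ and $x^n_{t'_n}$ converge.

Fix a small $w$ and a large $n_0$. For $n\ge n_0$, follow $x^n$ from time $s_n$ to time $t_n'$. Then follow $x^{n_0}$ from time $t'_{n_0}$ until a later time congruent to $s_{n_0}$ modulo its period. This second segment is the same for all $n$. We get a periodic pseudo-orbit with two jumps, each at most $w$.

Each of its two segments runs from a contracting time $k'$ to an expanding time $k''$. On such a segment put
$$w_k=w\exp\max\Big\{\sum_{k'\le l<k}(a_l+\theta),\ -\sum_{k\le l<k''}(b_l-\theta)\Big\}.$$
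Then $w_k\le w$, with equality at both ends, and $\log(w_{k+1}/w_k)$ lies between $a_k+\theta$ and $b_k-\theta$. Lemma \ref{shad} gives a periodic orbit $z^n$ of $f$, of index $i$, within $Cw$ of the pseudo-orbit. We take $w$ so small that $a_i$ and $b_i$ vary by less than $\theta$ over this distance. After passing to a subsequence there are two cases.

1) $(t'_n-t_n)/(t'_n-s_n)\to0$. By \eqref{gapb}, the average of $b_i$ on $z^n$ is at most $2\theta+o(1)<\eta$. This contradicts Lemma \ref{linear}.

2) This ratio is bounded away from zero. Let $\nu$ be a limit of the empirical measures of the parts of $z^n$ that correspond to $[t_n,t_n')$. It is invariant and carried by $P_i$, and \eqref{gapa} gives $\int a_i\,d\nu\ge-2\theta>-\eta$. So a set of positive measure of its ergodic components satisfies $\int a_i>-\eta$.

By Theorem \ref{ecl}, each of these components is a limit measure of some index $j$. By Lemma \ref{star}(a) and (b), $j<i$. By Lemma \ref{cont}, the component is carried by $P_j$. Hence $\nu(K)>0$ for some basic piece $K$ of index less than $i$. So there is $c>0$ such that, for every neighborhood of $K$, the orbits $z^n$ with $n$ large spend a proportion at least $c$ of their time in it. They are not contained in the neighborhood $U$ of $K$, because they have index $i$. This contradicts Lemma \ref{time}.
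\end{proof}

\subsection{The nonwandering set.}

We can now use the notation $P$, $U_1,\dots,U_s$ and $W$ of Section 2. By Theorem \ref{ecl} and Lemma \ref{cont}, every invariant measure of $f$ is carried by $P$.

\begin{prop}\label{nocycle}
The number of times that an orbit is outside $W$ is uniformly bounded, and there are no cycles.
\end{prop}

\begin{proof}
Take an orbit segment with both ends outside $W$ and with $n$ points outside $W$. It makes at most $n$ visits to each $U_a$. For each basic piece, remove the exceptional visit of Lemma \ref{time}. One of the remaining subsegments has length at least $n/(s+1)$. It spends at most $s\epsilon_kn$ iterates in the union of the sets $U_a^k$, where we take the same $\epsilon_k$ for all pieces. If $n$ could be arbitrarily large, we would get an invariant measure giving $P$ mass at most $s(s+1)\epsilon_k$. For large $k$ this is less than one, a contradiction.

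Suppose now that there is a cycle. We may assume that its basic pieces $K_1,\dots,K_q$ are different. Each orbit $y^a$ leaves $W$. Let $u^a$ be its last point before it first leaves $W$, and let $v^a$ be its last point outside $W$. These points are not in $P$.

Different orbits $y^a$ are disjoint, because they have different limit sets in the future. None of them passes twice through a point outside $P$, since such a point would be periodic. They accumulate only on $P$. Hence each of the points $u^a,v^a$ is at distance at least some $c>0$ from $P$ and from all other terms of these orbits.

Given $\delta'>0$, join $f(v^{a-1})$ to $u^a$ by a $\delta'$-pseudo-orbit in the neighborhood of $K_a$. It follows $y^{a-1}$, then an orbit in $K_a$, then $y^a$. Shadow it by a true orbit segment. Alternate these segments with the parts of the $y^a$ from $f(u^a)$ to $v^a$.

This gives a periodic sequence whose only jumps have size at most $C\delta'$ and occur at points with $\iota\ge\min(1,c/2)$. Apply Lemma \ref{real} and let $\delta'\to0$. We find that $v^1\in P_j^*$ for some $j$. This contradicts Lemma \ref{cont}.
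\end{proof}

By Lemma \ref{chain}, $P$ is the chain recurrent set. Since $P\subset\Omega(f)$ and nonwandering points are chain recurrent, $\Omega(f)=P$. So $f$ satisfies Axiom A and has no cycles. This proves that (1) implies (2).

\section{Sufficient conditions}

The remaining implications follow classical lines (compare \cite{prz,qu,br}).

\noindent\emph{Proof that (2) implies (3).}
The limit sets of a full orbit are nonwandering. So Lemma \ref{chain} applies, and $\Omega(f)$ is the chain recurrent set. That set is upper semicontinuous. Hence for $g$ close to $f$, $\Omega(g)$ lies in an arbitrarily small neighborhood of $\Omega(f)$.

By Lemma \ref{shad}, each full orbit of $f$ in $\Omega(f)$ is shadowed by a unique full orbit of $g$. By uniqueness and compactness, the resulting map is continuous and injective, and it commutes with the shift. It is also close to the inclusion.

Periodic orbits are dense among the full orbits in $\Omega(f)$: close up a long segment inside its basic piece and shadow it. So the image consists of full orbits in $\Omega(g)$. Conversely, a full orbit in $\Omega(g)$ is shadowed by a full orbit of $f$ in $W$. That orbit lies in $\Omega(f)$, so the map is onto. \qed

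\noindent\emph{Proof that (3) implies (4) and (4) implies (1).}
The fixed points of $g^n$ correspond to the fixed points of $\sigma^n$, and they are nonwandering. So (4) follows from (3). For the same reason it follows from inverse limit stability and from $\Omega$-stability.

Assume (4) on an open neighborhood of $f$. By the Kupka--Smale theorem for endomorphisms \cite{sh}, this neighborhood contains a map whose periodic points are all hyperbolic. So the numbers in (4) are finite.

Suppose that a map in the neighborhood has a periodic point with an eigenvalue of modulus one. By Franks' lemma we can make the map linear near that orbit, with an eigenvalue that is a root of unity. Some iterate then has infinitely many fixed points, a contradiction. \qed

This completes the proof of Theorem \ref{main}.

\noindent\emph{Proof of Theorem \ref{inverse}.}
An inverse limit stable map satisfies (4). By Theorem \ref{main} it satisfies Axiom A, and by (K1) the strong transversality condition. The converse is (K2). \qed

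\section{Examples and Questions}

The conclusion of Theorem \ref{main} cannot be strengthened by excluding critical points from $\Omega(f)$. If $\varphi$ is an Axiom A diffeomorphism without cycles, the map $(x,y)\mapsto(\varphi(x),y_0)$ of a product of closed manifolds satisfies (2), and all its points are critical. Berger and Rovella \cite{br} describe a transitive Anosov map of the torus whose critical set is persistently nonempty. So there is an open set of stable maps to which (K3) does not apply.

Theorem \ref{ecl} shows that a point in the support of an invariant measure is a limit of periodic points of perturbations of $f$. This includes every point of a minimal set. The proof uses the measure in an essential way.

\noindent{\bf Question 1:} Is every recurrent point of an arbitrary $C^1$ map a limit of periodic points of $C^1$ perturbations?

By Theorem \ref{main}, the description of the $C^1$ $\Omega$-stable maps is reduced to a problem about Axiom A maps without cycles. One has to decide when the conjugacy of full orbits descends to the nonwandering sets. In the absence of critical points, Przytycki \cite{prz} showed that this happens when each basic piece is expanding or $f$ is injective on it, and only then.

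\noindent{\bf Question 2:} What is the corresponding condition for a basic piece that contains critical points?

\end{document}
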